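\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Anomalous dissipation for a rigid body in a viscous incompressible fluid with Navier conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a rigid body moving freely along the axis of a container filled with a viscous incompressible fluid, in dimension two or three, with Navier slip conditions on both solid surfaces. The shapes are smooth and convex, and the body cannot touch the container without sealing off a pocket of fluid. A ball in an elongated spheroid is an example.
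We first prove that symmetric solutions are global, smooth and free of collisions.
We then determine their inviscid limit for all times, when the initial flow is irrotational. The system follows the Euler dynamics until the inviscid body reaches the wall, and at that instant viscosity dissipates the whole energy. We compute the shares of the bulk and of the wall friction, and the distance, of order $\nu^4$, at which the body stops.
Finally we show that the anomaly persists for an open set of symmetric rotational data.
Thus anomalous dissipation occurs with no external force, with smooth boundaries, and with smooth initial data which do not depend on the viscosity.
\end{abstract}

\section{Introduction}

For a rigid body moving in an incompressible fluid with Navier slip conditions, Planas and Sueur \cite{PS} proved that the viscous dynamics converges to the inviscid one in the energy space, and that the dissipated energy tends to zero, as long as the inviscid solution is smooth. Their system fills the whole space. They suggested looking next at a bounded container, where weak solutions exist up to collision \cite{GVH}; see \cite{Wang,Bravin} for strong solutions and uniqueness in the plane.

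A new feature appears in a container. In a perfect fluid the body can reach the wall in finite time \cite{HM,MR,HSS}, and the smooth solution then ceases to exist. This paper is about the inviscid limit at and after such a time.

\medskip

The question is an instance of a central one in fluid mechanics: can an incompressible flow dissipate, in a fixed time, an amount of energy which does not vanish with the viscosity $\nu$? In the examples that we know for the Navier-Stokes equations, this anomaly is produced by a force depending on $\nu$ \cite{BD,CP}, by initial data which become rough as $\nu\to0$ \cite{LYZ}, or by suction through a permeable wall \cite{YMMV}. The recent paper \cite{BBT} obtains an anomaly of energy or enstrophy for a hydrostatic model, and describes the unforced Navier-Stokes problem as open. In a fixed two-dimensional domain there is no anomaly for smooth data, with periodic or with Navier conditions \cite{CMR,LNP}, and in the periodic case this extends to very singular data \cite{DRP}.

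\medskip

We prove that the anomaly does occur in the system of \cite{PS}, set in a container, both in dimension two and in dimension three. Throw the unit ball along the long axis of the spheroid with semi-axes $2,2,5$, the initial flow being potential, with total energy $E_0$. Fix any friction coefficient $\alpha\geq0$. For each $\nu>0$ the solution $u^\nu$ is global and smooth. There is an explicit time $T^*$ such that
\[
\lim_{\nu\to0}\ 2\nu\int_0^T\!\!\int |D(u^\nu)|^2\,dx\,dt=
\begin{cases}
0&\text{if } T<T^*,\\[2pt]
\dfrac{\kappa}{\kappa+2\alpha}\,E_0&\text{if } T>T^*,
\end{cases}
\]
where $\kappa>0$ is the relative curvature of the two surfaces at contact. The rest of the energy is lost at the same instant by wall friction. To our knowledge this is the first example of anomalous dissipation for an unforced Navier-Stokes flow with smooth impermeable solid boundaries and smooth data independent of $\nu$. The precise statements are Theorems \ref{main} and \ref{robust}.

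\medskip

The mechanism is the following. Let $h$ be the height of the body above its contact position. The fluid caught under the body must escape through a neck of width $h$ and length $\sqrt h$. For the potential flow the added mass is of order $h^{-1/2}$ and the dissipation rate is of order $\nu h^{-3/2}|h'|^2$. If this flow kept its energy we would have $|h'|\simeq h^{1/4}$. The wall would be reached in finite time, at the cost $\nu\int_0 h^{-5/4}dh=+\infty$. So the potential flow has to lose its energy, however small $\nu$ is.

The difficulty is to exclude that it hands this energy over to vortices, which need not dissipate it. The walls of the neck do create vorticity, with no bound uniform in $\nu$. Our key estimate says that the inertial force exerted on the body by the rotational part of the flow is $O(h^{-6/7})$, uniformly in $\nu$. This is integrable in $h$, so the force does almost no work near the contact.

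\medskip

Several ingredients come from earlier work. Soft landing caused by a divergent added mass was analysed by Munnier and Ramdani \cite{MR}, and we claim no novelty for the inviscid picture. The maximum principle for the vorticity under Navier conditions is that of \cite{CMR,LNP}, combined in dimension three with the classical equation for $\omega/r$ \cite{UY}. Computing the dissipation on the potential flow is Levich's idea \cite{Levich}. Excluding collisions by means of a non-integrable drag is the method of Hillairet \cite{Hillairet} for the no-slip condition. With slip, collisions at a single point do occur \cite{GVHW}, and it is the sealed pocket which prevents them here. That rigid bodies stick to the wall as $\nu\to0$ was observed for a reduced lubrication model in \cite{GSST}.

\medskip

Let us say plainly what is not done. The anomaly comes from a collision singularity of the inviscid system, and not from a turbulent cascade. The problem for a fluid alone in a fixed domain is not settled here, nor is the inviscid limit with the no-slip condition \cite{Kato,Sueur}. Moreover all our solutions are symmetric about the axis.

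\medskip

Here is the plan of the paper.
\begin{itemize}
\item Section \ref{system} describes the geometry and the equations.
\item Section \ref{global} contains estimates which are uniform up to contact, and the proof that symmetric solutions are global and smooth.
\item Section \ref{inviscid} describes the inviscid solution.
\item Section \ref{limit} states the main results, which are proved in Section \ref{proofs}.
\end{itemize}

\section{The viscous system in a container}
\label{system}

Let $d\in\{2,3\}$. We write $x=(x',z)\in\R^{d-1}\times\R$ and $r=|x'|$. A set or a vector field is called \emph{symmetric} if it is invariant under the group $O(d-1)$ acting on $x'$. In dimension three, symmetric fields are the axisymmetric fields without swirl.

The container $\Omega$ is a bounded convex open set, and the body $\cS_0$ is a compact convex set with nonempty interior. Both are symmetric, have a $C^\infty$ boundary, and have a horizontal plane of symmetry. We set
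\[
\cS_h:=\cS_0+he_z,\qquad \cF_h:=\Omega\setminus\cS_h .
\]
The values of $h$ for which $\cS_h\subset\Omega$ form an open interval. We assume that it is not empty and normalize it to be $I=(0,\bar h)$. Our geometric assumption is the following.

\begin{itemize}
\item[(S)] The contact set $\cC:=\cS_0\cap\partial\Omega$ is of the form $\{r=r_*,\ z=z_*\}$ with $r_*>0$. On $\cC$ the curvature of the meridian of $\partial\cS_0$ exceeds that of $\partial\Omega$ by a number $\kappa>0$.
\end{itemize}

Thus $\cC$ is a pair of points or a circle, and we set $|\cC|:=2$ or $|\cC|:=2\pi r_*$ accordingly. Let $\sigma$ be the vertical component of the inner unit normal of $\Omega$ on $\cC$. It is positive, since $\Omega$ is convex and contains $\cC+he_z$ for $h\in I$.

For instance (S) holds for a unit ball in $\Omega=\{r^2/a^2+z^2/b^2<1\}$ when $1<a$ and $a^2<b$. Indeed the squared distance from a point of the axis to the point of $\partial\Omega$ at height $z$ is a strictly convex quadratic function of $z$, and one finds $r_*^2=(b^2-a^4)/(b^2-a^2)$.

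\medskip

The fluid has density $1$ and the body has mass $m>0$, distributed symmetrically. A symmetric flow exerts no torque and no horizontal force, so the equations of the free body and of the fluid reduce to
\begin{gather}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \div u=0\qquad\text{in }\cF_{h(t)},\label{NS}\\
(u-u_\cS)\cdot n=0,\qquad \big(D(u)n+\alpha(u-u_\cS)\big)_{\rm tan}=0\qquad\text{on }\partial\cF_{h(t)},\label{Navier}\\
mh''=-e_z\cdot\int_{\partial\cS_{h(t)}}\Sigma n,\label{Newton}\\
h(0)=h_0,\qquad h'(0)=\ell_0,\qquad u|_{t=0}=u_0.\label{data}
\end{gather}
Here $D(u)$ is the symmetric part of $\nabla u$, $\Sigma=-p\,{\rm Id}+2\nu D(u)$, and $n$ is the unit normal pointing out of the fluid. The solid velocity $u_\cS$ equals $h'e_z$ on the body and $0$ on $\partial\Omega$. The constant $\alpha\geq0$ is fixed throughout.

An \emph{admissible field} on $\cF_h$ is a symmetric divergence-free $v\in C^\infty(\overline{\cF_h})$, given with a solid velocity $v_\cS$, equal to some $\lambda e_z$ on the body and to $0$ on $\partial\Omega$, such that $(v-v_\cS)\cdot n=0$. An \emph{admissible datum} consists of $h_0\in I$ and of an admissible field $u_0$ on $\cF_{h_0}$ with $\lambda=\ell_0$. The energy is
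\[
E:=\frac12\int_{\cF_h}|u|^2+\frac m2|h'|^2 .
\]
If $d=2$ we set $\xi:=\omega:=\partial_1u_z-\partial_zu_1$. If $d=3$ we set $\omega:=\partial_ru_z-\partial_zu_r$ and $\xi:=\omega/r$. The initial values are denoted by $E_0$ and $\xi_0$.

\begin{Definition}
A regular solution on $[0,T)$ is a symmetric solution of \eqref{NS}--\eqref{data} which is $C^\infty$ up to the boundary for $0<t<T$, and such that $h\in C^1([0,T);I)$, $\xi$ is bounded on $[0,T']$ for each $T'<T$, and $\xi(t)$, extended by zero, tends to $\xi_0$ in $L^2$ as $t\to0$.
\end{Definition}

\section{Global regular solutions}
\label{global}

In this section we split the velocity into a potential and a rotational part, we estimate both up to contact, and we deduce that regular solutions are global.

The letters $c$ and $C$ denote positive constants which depend only on $\Omega$, $\cS_0$, $m$ and $\alpha$. We write $\|\cdot\|$ for the $L^2$ norm over the domain, $\|\cdot\|_\partial$ for the $L^2$ norm over its boundary, and $\oint$ for integrals over the boundary.

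\subsection{A change of unknowns}

If $d=2$, let $\cG_h:=\cF_h$; stream functions on $\cG_h$ are odd in $x_1$. If $d=3$, let $\cG_h\subset\R^4\times\R$ be the smooth domain of revolution with the same meridian section as $\cF_h$; stream functions on $\cG_h$ depend only on $(r,z)$. We set
\[
\cB\Gamma:=(-\partial_z\Gamma,\ \partial_1\Gamma)\ \text{ if }d=2,\qquad
\cB\Gamma:=(-x'\partial_z\Gamma,\ 2\Gamma+x'\cdot\nabla'\Gamma)\ \text{ if }d=3 .
\]
The last formula defines a divergence-free field on $\cF_h$, whose Stokes stream function is $r^2\Gamma$. It also defines a field on $\cG_h$, whose divergence is $-2\partial_z\Gamma$. In both dimensions the function $\xi$ associated with $\cB\Gamma$ is $\Delta\Gamma$, the Laplacian being that of $\cG_h$.

Near the body let $\Theta_\cS:=x_1$ if $d=2$ and $\Theta_\cS:=1/2$ if $d=3$, so that $\cB\Theta_\cS=e_z$. Near the container let $\Theta_\cS:=0$. Let $\Theta$ be the harmonic function in $\cG_h$ which equals $\Theta_\cS$ on the boundary, and let
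\[
V=V_h:=\cB\Theta,\qquad M(h):=m+\int_{\cF_h}|V|^2 .
\]
The field $V$ is admissible with $\lambda=1$, and curl-free. Since the meridian section is simply connected, symmetric curl-free fields are gradients. So $V$ is the gradient of the Kirchhoff potential, and $M$ is the sum of the mass and of the added mass. Both depend smoothly on $h\in I$.

Both components of the boundary meet the axis. Therefore an admissible velocity splits as
\begin{equation}\label{split}
u=h'V+w,\qquad w=\cB\Gamma,\qquad \Delta\Gamma=\xi\ \text{ in }\cG_h,\qquad \Gamma=0\ \text{ on }\partial\cG_h .
\end{equation}
The field $w$ is admissible with $\lambda=0$, hence orthogonal to gradients. It follows that
\[
E=P+K,\qquad P:=\tfrac12M(h)|h'|^2,\qquad K:=\tfrac12\|w\|^2 .
\]

In the meridian plane let $\tau$ be obtained by turning $n$ through the angle $\pi/2$, and define $k$ by $\partial_\tau n=k\tau$. Thus $k$ is the curvature of the meridian on $\partial\Omega$, and its opposite on $\partial\cS_h$. If $v$ is admissible, differentiating $(v-v_\cS)\cdot n=0$ along the boundary gives
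\begin{equation}\label{curv}
n\cdot\partial_\tau v=-k\,(v-v_\cS)\cdot\tau .
\end{equation}
Hence $2(D(u)n)\cdot\tau=\omega-2k(u-u_\cS)\cdot\tau$. For smooth symmetric flows of the form \eqref{split}, the equations \eqref{NS}--\eqref{Navier} hold for some pressure if and only if
\begin{gather}
\partial_t\xi+u\cdot\nabla\xi=\nu\Delta\xi\quad\text{in }\cG_{h(t)},\label{vort}\\
\xi=g:=2(k-\alpha)\,\partial_n\big(\Gamma+h'(\Theta-\Theta_\cS)\big)\quad\text{on }\partial\cG_{h(t)}.\label{vortbc}
\end{gather}

\subsection{Estimates in the neck}

We write the estimates for $0<h\leq\bar h/2$. By the up-down symmetry they hold on all of $I$, with $h$ replaced by $\hat h:=\min(h,\bar h-h)$.

The local width of the fluid domain is
\[
H:=d_1+d_2,\qquad d_1:=\dist(\cdot,\partial\Omega),\qquad d_2:=\dist(\cdot,\cS_h).
\]
It is a function of $(r,z)$, which we also regard as a function on $\cG_h$. By compactness, outside any fixed neighborhood of $\cC$ it is bounded from below uniformly in $h$. Near $\cC$, let $s$ be the Cartesian coordinate of the meridian plane along the common tangent, with origin on $\cC$. The two meridians are graphs over $s$ with slopes $O(|s|+h)$, and Taylor's formula gives
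\begin{equation}\label{width}
H=\big(1+O(|s|+h)\big)\Big(\sigma h+\frac\kappa2s^2\Big),\qquad |\nabla H|=O(|s|+h).
\end{equation}
Consequently, for all $\lambda>0$,
\begin{equation}\label{geom}
H\geq ch,\qquad |\nabla H|^2\leq CH,\qquad \big|\{H\leq\lambda\}\big|\leq C\lambda^{3/2},\qquad \oint\frac1H\leq Ch^{-1/2}.
\end{equation}

If $c_0$ is small, a ball of center $x$ and radius at most $c_0H(x)$ meets at most one component of the boundary, and $H$ is comparable to $H(x)$ on it. Up to translation these components are fixed smooth hypersurfaces. So the usual local elliptic and trace estimates hold on such balls, in their scale-invariant form, with constants independent of $h$. Moreover the domain can be covered with bounded overlap by balls of radius comparable to $c_0H$. We refer to these facts as the \emph{local estimates}.

\begin{Lemma}\label{dirichlet}
Let $\cO$ be $\cF_h$ or $\cG_h$, and let $f\in H^2(\cO)\cap H^1_0(\cO)$. Then
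\begin{gather}
\|H^{-1}\nabla f\|+\|\nabla^2f\|+\|H^{-1/2}\nabla f\|_\partial\leq C\|\Delta f\|,\label{D1}\\
\|\nabla f\|_\partial^2\leq C\|\nabla f\|\,\|\Delta f\| .\label{D2}
\end{gather}
If $\Delta f$ is bounded then, for every $\varepsilon>0$,
\begin{gather}
|\nabla f|\leq CH\|\Delta f\|_\infty\quad\text{in }\cO,\label{D3}\\
\|\nabla f\|_\infty\leq\varepsilon\|\Delta f\|_\infty+C_\varepsilon\|\nabla f\| .\label{D4}
\end{gather}
\end{Lemma}

\begin{proof}
Extend $f$ by zero in the body. Since $H\geq d_1$, Hardy's inequality in the container gives $\|f/H\|\leq C\|\nabla f\|$, and this is at most $C\|\Delta f\|$ by Poincar\'e's inequality. Applied to $f/H$, Hardy's inequality gives $\|f/H^2\|\leq C\|\nabla(f/H)\|$. By an integration by parts and \eqref{geom},
\[
\|\nabla(f/H)\|^2=-\int\frac{f\Delta f}{H^2}+\int\frac{f^2|\nabla H|^2}{H^4}
\leq\|f/H^2\|\big(\|\Delta f\|+C\|f/H\|\big).
\]
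Hence $\|f/H^2\|+\|H^{-1}\nabla f\|\leq C\|\Delta f\|$. Summing the local estimates we get $\|\nabla^2f\|\leq C(\|\Delta f\|+\|f/H^2\|)$ and, for $j=0,1$,
\[
\oint\frac{|\nabla f|^2}{H^j}\leq C\int\frac1{H^j}\Big(|\nabla f|\,|\nabla^2f|+\frac{|\nabla f|^2}{H}\Big).
\]
This proves \eqref{D1} and \eqref{D2}.

Assume now that $\|\Delta f\|_\infty=1$. Then $|f|\leq C$ by the maximum principle. Fix $\lambda_0>0$ so small that on $\{H<\lambda_0\}$ the functions $d_1,d_2$ are smooth and
\[
\Delta(d_1d_2)=|\nabla H|^2-2+d_1\Delta d_2+d_2\Delta d_1\leq-1 .
\]
On $\{H\geq\lambda_0/2\}$ the local estimates give $|\nabla f|\leq C$. Therefore $|f|\leq C\min(d_1,d_2)\leq Cd_1d_2$ on $\{H\geq\lambda_0\}$. By comparison, $|f|\leq Cd_1d_2$ also holds on $\{H<\lambda_0\}$. So $|f|\leq CH^2$ everywhere, and the local estimates yield \eqref{D3}.

Where $CH\leq\varepsilon$, \eqref{D4} follows from \eqref{D3}. Elsewhere we use the local estimate $|\nabla f|\leq C\rho\|\Delta f\|_\infty+C_\rho\|f\|$ on a ball whose radius $\rho$ is a small multiple of $\varepsilon$, and Poincar\'e's inequality.
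\end{proof}

Let us apply this to $w$. If $d=2$ we take $f=\Gamma$. If $d=3$ we take the components of $A:=\Gamma\,e_z\wedge x$ in $\cF_h$. This field is divergence-free, vanishes on the boundary and satisfies $\curl A=w$, so that $|\Delta A|=|\omega|$ and $\|\nabla A\|=\|w\|$. We obtain
\begin{gather}
\|w/H\|+\|\nabla w\|+\|H^{-1/2}w\|_\partial\leq C\|\omega\|,\qquad \|w\|^2_\partial\leq C\|w\|\,\|\omega\|,\label{W1}\\
|w|\leq CH\|\xi\|_\infty .\label{W2}
\end{gather}
Moreover $\|w\|^2$ and $\|\nabla\Gamma\|^2_{L^2(\cG_h)}$ are both constant multiples of $-\int_{\cG_h}\Gamma\xi$. So \eqref{D4} in $\cG_h$ gives
\begin{equation}\label{W3}
\|\nabla\Gamma\|_\infty\leq\varepsilon\|\xi\|_\infty+C_\varepsilon\|w\| .
\end{equation}

\subsection{Added mass and viscous resistance}

For admissible fields $v,v'$ we define
\[
\cD_0(v,v'):=2\int_{\cF_h}D(v):D(v'),\qquad
\cD(v,v'):=\cD_0(v,v')+2\alpha\oint(v-v_\cS)\cdot(v'-v'_\cS),
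\]
and we set $R_0(h):=\cD_0(V,V)$ and $R(h):=\cD(V,V)$. These functions are positive, because $V$ is not a rigid field.

If $\omega,\omega'$ are the vorticities of $v,v'$, then
\begin{equation}\label{identity}
\cD(v,v')=\int_{\cF_h}\omega\omega'+2\oint(\alpha-k)(v-v_\cS)\cdot(v'-v'_\cS).
\end{equation}
Indeed $2D(v):D(v')=\omega\omega'+2\div(v'\cdot\nabla v)$. In the boundary term $\oint(v'\cdot\nabla v)\cdot n$ we write $v'=(v'-v'_\cS)+v'_\cS$. The first part is computed by \eqref{curv}. The second is a multiple of the flux of $\partial_zv$ through $\partial\cS_h$, which vanishes because $\partial_zv$ is a curl.

\begin{Lemma}\label{potential}
We have $|\nabla\Theta|+|V|\leq C/H$ and $|\nabla V|\leq C/H^2$. As $h\to0$,
\begin{equation}\label{asym}
M(h)\sim\mu h^{-1/2},\qquad R_0(h)\sim\frac{\kappa\mu}{\sigma}h^{-3/2},\qquad R(h)\sim\frac{(\kappa+2\alpha)\mu}{\sigma}h^{-3/2},
\end{equation}
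where
\[
\mu:=\pi|\cC|\Big(\frac{r_*}{d-1}\Big)^2\sqrt{\frac2{\kappa\sigma}} .
\]
\end{Lemma}

\begin{proof}
The function $\Theta$ is bounded by the maximum principle, so the pointwise bounds follow from the local estimates. We claim that
\begin{equation}\label{plug}
H|V|\to\frac{r_*}{d-1}\qquad\text{uniformly as }H\to0 .
\end{equation}
Take a sequence of heights and of points at which $H\to0$, and dilate $\cG_h$ about these points by the factor $1/H$. By \eqref{width} the domains converge smoothly, up to a subsequence, to a flat slab of width one. The functions $\Theta$ converge, locally in $C^1$ up to the boundary, to a bounded harmonic function which is constant on each face. Such a function is affine. So $H|\nabla\Theta|$ tends to $r_*$ if $d=2$ and to $1/2$ if $d=3$, which gives \eqref{plug}.

For fixed $\lambda$ the region $\{H\geq\lambda\}$ contributes $O(1)$ to the integrals of $|V|^2$. Hence, by \eqref{width} and \eqref{plug},
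\[
\int_{\cF_h}|V|^2\sim|\cC|\Big(\frac{r_*}{d-1}\Big)^2\int_\R\frac{ds}{\sigma h+\kappa s^2/2}=\mu h^{-1/2}.
\]
In the same way the integral of $|V-V_\cS|^2$ over each component of the boundary is equivalent to
\[
|\cC|\Big(\frac{r_*}{d-1}\Big)^2\int_\R\frac{ds}{(\sigma h+\kappa s^2/2)^2}=\frac{\mu}{2\sigma}h^{-3/2},
\]
and it concentrates at $\cC$. There the values of $-k$ on the two components add up to $\kappa$. We conclude by \eqref{identity}.
\end{proof}

\begin{Lemma}\label{dissipation}
For $u$ as in \eqref{split},
\begin{gather}
|\cD(V,w)|\leq C\sqrt M\,\|\omega\|,\qquad \cD(u,w)\geq\tfrac12\|\omega\|^2-CE,\label{cross}\\
\big|\cD(u,u)-R|h'|^2-\|\omega\|^2\big|\leq\tfrac12\|\omega\|^2+CE,\label{coercive}\\
\cD(u,u)\leq C\big(\cD_0(u,u)+E\big).\label{bulk}
\end{gather}
\end{Lemma}

\begin{proof}
By \eqref{identity}, Lemma \ref{potential}, \eqref{geom} and \eqref{W1},
\[
|\cD(V,w)|\leq C\oint\frac{|w|}{H}\leq C\Big(\oint\frac1H\Big)^{1/2}\|H^{-1/2}w\|_\partial\leq C\sqrt M\,\|\omega\|,
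\]
and $\big|\cD(w,w)-\|\omega\|^2\big|\leq C\|w\|\,\|\omega\|$. Since $\sqrt M|h'|$ and $\|w\|$ are at most $\sqrt{2E}$, \eqref{cross} and \eqref{coercive} follow from Young's inequality. Finally \eqref{coercive} also holds for $\cD_0$ and $R_0$, and $R\leq CR_0$ by \eqref{asym}. This gives \eqref{bulk}.
\end{proof}

\subsection{The motion of the body}

The rotational part of the flow acts on the body through the inertial force
\[
\cN:=\int_{\cF_h}(w\cdot\nabla V)\cdot w .
\]
By Lemma \ref{potential} and \eqref{W1},
\begin{equation}\label{N1}
|\cN|\leq C\|w/H\|^2\leq C\|\omega\|^2 .
\end{equation}

\begin{Proposition}\label{balance}
For a smooth symmetric solution of \eqref{NS}--\eqref{Navier}, Newton's law \eqref{Newton} is equivalent to
\begin{equation}\label{ode}
\sqrt M\,\big(\sqrt M\,h'\big)'=\cN-\nu R\,h'-\nu\cD(V,w).
\end{equation}
If it holds, then
\begin{equation}\label{energy}
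E'=-\nu\cD(u,u),\qquad K'=-h'\cN-\nu\cD(u,w).
\end{equation}
\end{Proposition}

\begin{proof}
Let $D_t:=\partial_t+u\cdot\nabla$. For an admissible $v$ with solid velocity $\lambda e_z$, an integration by parts and \eqref{Navier} give
\begin{equation}\label{test}
\int_{\cF_h}D_tu\cdot v=-\nu\cD(u,v)+\lambda\,e_z\cdot\int_{\partial\cS_h}\Sigma n .
\end{equation}
Take $v=V$. By the transport theorem the left-hand side is $((M-m)h')'-\int u\cdot D_tV$. The fields $\partial_tV$ and $V\cdot\nabla V$ are gradients, so they are orthogonal to $w$, and
\[
\int u\cdot D_tV=h'\int V\cdot D_tV+\int w\cdot D_tV=\frac{h'}2\frac{dM}{dt}+\cN .
\]
The left-hand side of \eqref{test} is therefore $\sqrt M(\sqrt Mh')'-mh''-\cN$. This proves the equivalence.

Taking $v=u$ gives the identity for $E$. Multiplying \eqref{ode} by $h'$ gives $P'=h'\cN-\nu h'\cD(u,V)$, and $K=E-P$.
\end{proof}

It is useful to integrate \eqref{ode}. We set
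\[
y:=\sqrt M\,h',\qquad \Psi(h):=\int_h^{h_0}\frac{R}{\sqrt M},
\]
so that $y^2=2P$, and we get
\begin{equation}\label{integrated}
y(t)=y(0)+\nu\Psi(h(t))+\int_0^t\frac{\cN-\nu\cD(V,w)}{\sqrt M}\,dt' .
\end{equation}
By \eqref{asym},
\begin{equation}\label{Psi}
\Psi(h)\sim\frac{4(\kappa+2\alpha)\sqrt\mu}{\sigma}\,h^{-1/4}\qquad\text{as }h\to0,
\end{equation}
and similarly $\Psi\to-\infty$ as $h\to\bar h$. We also record that, by \eqref{coercive} and \eqref{energy},
\begin{equation}\label{enstrophy}
\nu\int_{t_1}^{t_2}\|\omega\|^2\leq 2E(t_1)+C\nu(t_2-t_1)E_0 .
\end{equation}

\subsection{Global existence and absence of collision}

\begin{Theorem}\label{existence}
For every $\nu>0$ and every admissible datum, the system \eqref{NS}--\eqref{data} has a unique regular solution on $[0,+\infty)$. In particular the body never touches the container. With $L^2:=E_0+\|\xi_0\|_\infty^2$, this solution satisfies
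\begin{equation}\label{maxprinc}
\|\xi(t)\|_\infty\leq CL\,\sup_{0\leq t'\leq t}\hat h(t')^{-3/4},
\end{equation}
where $C$ does not depend on $\nu$.
\end{Theorem}

\begin{proof}
We proceed in three steps.

\medskip
\textbf{Local existence.} We recast \eqref{vort}--\eqref{vortbc} as a heat equation for $\Gamma$. Given $(h,h',\Gamma)$, let $Q$ solve
\[
\Delta Q=-u\cdot\nabla\xi\ \text{ in }\cG_h,\qquad Q=-\nu g-u_\cS\cdot\nabla\Gamma\ \text{ on }\partial\cG_h .
\]
For smooth functions, \eqref{vort}--\eqref{vortbc} is equivalent to
\begin{equation}\label{heat}
\partial_t\Gamma=\nu\Delta\Gamma+Q\ \text{ in }\cG_{h(t)},\qquad \Gamma=0\ \text{ on }\partial\cG_{h(t)} .
\end{equation}
Indeed \eqref{vort} says that the two sides of \eqref{heat} have the same Laplacian. Since $\partial_t\Gamma=-u_\cS\cdot\nabla\Gamma$ on the boundary, \eqref{vortbc} says that they have the same trace.

The term $Q$ is of lower order. Fix $q>20$, with conjugate exponent $q'$. For $\varphi\in W^{2,q'}\cap W_0^{1,q'}$,
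\[
\int Q\,\Delta\varphi=\int\xi\,\div(\varphi u)-\oint(\nu g+u_\cS\cdot\nabla\Gamma)\,\partial_n\varphi .
\]
If $\Gamma\in W^{7/4,q}$, then $u$, $\div u$ and $\nabla\Gamma$ are in $C^{1/2}$. Hence $\div(\varphi u)\in W^{1/4,q'}$, and $\xi=\Delta\Gamma$ lies in the dual space $W^{-1/4,q}$. So $Q$ is a continuous polynomial map of $(h',\Gamma)\in\R\times W^{7/4,q}$ with values in $L^q$. By \eqref{identity}, the same is true, with real values, for the right-hand side of \eqref{ode}.

We pull everything back to $\cG_{h_0}$ by diffeomorphisms which depend smoothly on $h\in I$, commute with the symmetries, and are translations near the body and the identity near the container. Then \eqref{ode} and \eqref{heat} become an equation
\[
Y'+\mathcal A(Y)Y=F(Y)\qquad\text{for }Y=(h,h',\Gamma),
\]
with $X_0=\R^2\times L^q$ and $X_1=\R^2\times(W^{2,q}\cap W^{1,q}_0)$, restricted to stream functions. Here $\mathcal A(Y)$ acts on $\Gamma$ as a scalar elliptic operator with Dirichlet condition, depending only on $h$, and so it has maximal $L^q$ regularity. The pair $(\mathcal A,F)$ is smooth on the open subset $\{h\in I\}$ of the trace space $(X_0,X_1)_{1-1/q,q}$, with values in $\mathcal L(X_1,X_0)\times X_0$.

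Under these hypotheses there is a unique maximal solution in $W^{1,q}_{\rm loc}([0,T);X_0)\cap L^q_{\rm loc}([0,T);X_1)$. It belongs to $C^\infty((0,T);X_1)$, and $T=+\infty$ if its orbit is relatively compact in this open set \cite[Sections 5.1 and 5.2]{PrSi}. By interpolation $F(Y)$ is H\"older continuous in time with values in $X_0$. As $Y(0)\in X_1$, the linear theory \cite[Chapter 6]{Lunardi} gives $Y\in C([0,T);X_1)$.

For $j\geq2$, if $\Gamma$ and all its time derivatives are in $W^{j,q}$, then $Q$ and all its time derivatives are in $W^{j-1,q}$. By elliptic regularity in \eqref{heat} and induction, the solution is $C^\infty$ for $t>0$. By Proposition \ref{balance} it solves \eqref{NS}--\eqref{data}. Conversely, a regular solution provides a solution $Y$ in the above class, whence uniqueness.

\medskip
\textbf{Bound on the vorticity.} Let $t<T$. Since $\Gamma$ is continuous in time with values in $C^1$, the functions $g$ and $\div u$ are bounded up to time $t$. Let $\Lambda$ be the larger of $\|\xi_0\|_\infty$ and of the supremum of $|g|$ up to time $t$. The function $\phi:=(|\xi|-\Lambda)_+$ vanishes on the boundary, and by \eqref{vort}
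\[
\frac d{dt}\int_{\cG_h}\phi^2\leq\|\div u\|_\infty\int_{\cG_h}\phi^2 .
\]
It tends to $0$ in $L^2$ at the initial time. So $|\xi|\leq\Lambda$ up to time $t$, and the solution is regular.

By \eqref{energy} and \eqref{asym}, $|h'|\leq C\sqrt{E_0}\,\hat h^{1/4}$. Thus \eqref{vortbc}, Lemma \ref{potential} and \eqref{W3} give
\[
|g|\leq C\|\nabla\Gamma\|_\infty+C\frac{|h'|}{\hat h}\leq\tfrac12\|\xi\|_\infty+C\sqrt{E_0}\,\hat h^{-3/4},
\]
and \eqref{maxprinc} follows.

\medskip
\textbf{Absence of collision.} Suppose that $T<+\infty$. By \eqref{N1} and \eqref{cross}, the integrand in \eqref{integrated} is bounded by $C(\|\omega\|^2+\nu\|\omega\|)$, which is integrable on $(0,T)$ by \eqref{enstrophy}. Also $|y|\leq\sqrt{2E_0}$. So $\Psi(h(t))$ is bounded, and $h$ stays in a compact subset of $I$. By \eqref{maxprinc}, $\Gamma$ is bounded in $W^{2,q}$. The orbit is then relatively compact, a contradiction.
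\end{proof}

In dimension two this solution is also the only weak solution, by the uniqueness theorem of \cite{Bravin}. We shall not use this fact.

\section{The irrotational solution of the inviscid system}
\label{inviscid}

In the inviscid system $\nu=0$, and only the first condition of \eqref{Navier} is kept. Let $h_0\leq\bar h/2$, $\ell_0<0$ and $u_0=\ell_0V_{h_0}$. A field $h'V_h$ solves the Euler equations, with the pressure given by Bernoulli's formula. By the proof of Proposition \ref{balance}, Newton's law then reads $(\sqrt Mh')'=0$. So we obtain a classical solution by setting
\[
(h^E)'=-\sqrt{\frac{2E_0}{M(h^E)}},\qquad h^E(0)=h_0,\qquad u^E=(h^E)'\,V_{h^E}.
\]
By \eqref{asym} it reaches the wall at the finite time
\[
T^*:=\int_0^{h_0}\sqrt{\frac{M(h)}{2E_0}}\,dh,
\]
and $h^E(t)$ behaves like $(T^*-t)^{4/3}$. The body lands with zero velocity. The energy remains equal to $E_0$ and, by Lemma \ref{potential}, it concentrates on $\cC$ as $t\to T^*$.

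The motion can be continued by time reversal, that is by $h^E(2T^*-t)$ and $-u^E(2T^*-t)$. This is an elastic rebound, with a continuous body velocity and with energy $E_0$ at all times $t\neq T^*$. We are going to see that viscosity selects a different continuation.

\section{Inviscid limit}
\label{limit}

We denote by $(h^\nu,u^\nu)$ the solution given by Theorem \ref{existence} and by $E^\nu$ its energy. Velocities are extended to $\Omega$ by the velocity of the body. Let $\delta_*$ be the uniform probability measure on $\{T^*\}\times\cC$. Here is our main result.

\begin{Theorem}\label{main}
Let $d\in\{2,3\}$ and $\alpha\geq0$, and assume {\rm(S)}. Let $h_0\leq\bar h/2$, $\ell_0<0$ and $u_0=\ell_0V_{h_0}$. The following holds as $\nu\to0$.
\begin{enumerate}
\item For $T<T^*$, $h^\nu\to h^E$ in $C^1([0,T])$ and $u^\nu\to u^E$ in $L^\infty(0,T;L^2(\Omega))$. For $t>T^*$, $E^\nu(t)\to0$.
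\item Weakly in the sense of finite measures on $[0,+\infty)\times\overline\Omega$,
\begin{align*}
2\nu|D(u^\nu)|^2\,dx\,dt&\rightharpoonup\frac{\kappa}{\kappa+2\alpha}\,E_0\,\delta_*,\\
2\alpha\nu|u^\nu-u^\nu_\cS|^2\,dS\,dt&\rightharpoonup\frac{2\alpha}{\kappa+2\alpha}\,E_0\,\delta_*,
\end{align*}
where the first measure is carried by the fluid and the second by its boundary. On the other hand $\nu\int_0^T\|\omega^\nu\|^2\to0$ for every $T$.
\item Uniformly on bounded time intervals,
\[
E^\nu(t)=E_0\Big(1-\nu\Big(\frac{h_\infty}{h^\nu(t)}\Big)^{1/4}\Big)^2+o(1),\qquad
h_\infty:=\frac{64\,\mu^2(\kappa+2\alpha)^4}{\sigma^4E_0^2}.
\]
In particular $h^\nu(t)/\nu^4\to h_\infty$ for every $t>T^*$.
\end{enumerate}
\end{Theorem}

The anomaly does not require an irrotational initial flow. Let $K_0$ be the initial value of $K$.

\begin{Theorem}\label{robust}
There is a constant $C$, depending only on $\Omega$, $\cS_0$, $m$ and $\alpha$, with the following property. Consider an admissible datum with $h_0\leq\bar h/2$ and $\ell_0<0$. Assume that, for some $\eta\in(0,h_0]$,
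\begin{equation}\label{condition}
K_*:=K_0\,e^{C(1/\eta-1/h_0)}+C\big(E_0+\|\xi_0\|_\infty^2\big)\eta^{1/7}<E_0 .
\end{equation}
Then there is $T>0$ such that
\[
\liminf_{\nu\to0}\ \nu\int_0^T\!\!\int_{\cF_{h^\nu(t)}}|D(u^\nu)|^2\geq\frac{E_0-K_*}{C}>0 .
\]
\end{Theorem}

Let us comment on these statements.

Condition \eqref{condition} is open. For any prescribed rotational part $w_0$ it holds as soon as the body is thrown fast enough. Taking $\eta=h_0$, it also holds for data with a large share of rotational energy, provided the initial gap is small enough. It holds as well for some data which satisfy both Navier conditions \eqref{Navier}. To see this, add to a potential flow the field $\cB\Gamma_0$, where $\Gamma_0$ is supported within distance $\varepsilon$ of the boundary, with $\Gamma_0=\partial_n\Gamma_0=0$ and $\Delta\Gamma_0=g$ on the boundary. This can be done with $\|\xi_0\|_\infty=O(1)$ and $K_0=O(\varepsilon^3)$.

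\medskip

The first part of Theorem \ref{main} says that the limit of vanishing viscosity is a totally inelastic collision, although the body lands with zero velocity. It also shows that the restriction to the lifetime of the smooth solution in \cite{PS} is necessary in a container. The convergence of the body's velocity in $H^1$, obtained there, cannot hold up to $T^*$ either, since $(h^E)'$ behaves like $(T^*-t)^{1/3}$.

\medskip

The second part shows that wall friction is not the cause of the anomaly. For perfect slip, $\alpha=0$, all the energy is dissipated in the bulk. It is dissipated by irrotational strain, which is possible because of the curvature term in \eqref{identity}.

\section{Proof of Theorems \ref{main} and \ref{robust}}
\label{proofs}

We drop the index $\nu$. In this section $h_0\leq\bar h/2$ and $\ell_0<0$.

\subsection{The energy transferred to the vorticity}

For $0<\delta<P(0)$ we set
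\[
t_\delta:=\inf\{t:\ P(t)\leq\delta\},\qquad T_\delta:=\int_0^{h_0}\sqrt{\frac{M(h)}{2\delta}}\,dh<+\infty .
\]
On $[0,t_\delta)$ the velocity $h'$ does not vanish, so
\begin{equation}\label{descent}
h'\leq-\sqrt{2\delta/M(h)} .
\end{equation}
Since $h$ stays positive by Theorem \ref{existence}, it follows that
\begin{equation}\label{tdelta}
t_\delta\leq T_\delta,\qquad P(t_\delta)=\delta .
\end{equation}
Thus the potential flow loses its energy within a time independent of $\nu$. The next lemma, which is the key estimate, bounds the part of this energy which goes into $K$.

\begin{Lemma}\label{key}
On $[0,t_\delta]$,
\begin{equation}\label{N2}
|\cN|\leq C\min\big(Kh^{-2},\ L^2h^{-6/7}\big),
\end{equation}
and, for every $\eta\in(0,h_0]$,
\begin{equation}\label{transfer}
K(t)+\frac\nu2\int_0^t\|\omega\|^2\leq\big(K_0+C\nu T_\delta E_0\big)e^{C(1/\eta-1/h_0)}+CL^2\eta^{1/7}.
\end{equation}
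\end{Lemma}

\begin{proof}
The first bound in \eqref{N2} follows from \eqref{N1} and $H\geq ch$. For the second, note that $h$ is decreasing, so \eqref{maxprinc} gives $\|\xi\|_\infty\leq CLh^{-3/4}$. In \eqref{N1} we use the energy where $H>\lambda$, and we use \eqref{W2} and \eqref{geom} where $H\leq\lambda$. This gives
\[
|\cN|\leq C\int\frac{|w|^2}{H^2}\leq C\frac{E_0}{\lambda^2}+C\|\xi\|_\infty^2\lambda^{3/2}\leq CL^2\big(\lambda^{-2}+h^{-3/2}\lambda^{3/2}\big).
\]
For $\lambda=h^{3/7}$ both terms in the last bracket equal $h^{-6/7}$.

Let $Z(t)$ be the left-hand side of \eqref{transfer}. By \eqref{energy} and \eqref{cross},
\[
Z'\leq|h'|\,|\cN|+C\nu E_0 .
\]
As long as $h\geq\eta$ we use $|\cN|\leq CZh^{-2}$ and Gronwall's lemma, with $\int|h'|h^{-2}dt\leq1/\eta-1/h_0$. Once $h<\eta$ we use the second bound in \eqref{N2}, with $\int|h'|h^{-6/7}dt\leq7\eta^{1/7}$. This yields \eqref{transfer}.
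\end{proof}

\subsection{Proof of Theorem \ref{robust}}

Take the constant in \eqref{condition} at least as large as the one in \eqref{transfer}. Let $\delta:=(E_0-K_*)/2$, which is smaller than $P(0)=E_0-K_0$, and let $T:=T_\delta$. The energy is nonincreasing, so by \eqref{tdelta} and \eqref{transfer}
\[
\limsup_{\nu\to0}E(T)\leq\delta+\limsup_{\nu\to0}K(t_\delta)\leq\delta+K_*=E_0-\delta .
\]
By \eqref{energy} and \eqref{bulk},
\[
E_0-E(T)\leq C\nu\int_0^T\cD_0(u,u)+C\nu TE_0 .
\]
The result follows, after enlarging the constant.\qed

\subsection{Two consequences for irrotational data}

From now on $\xi_0=0$, so that $K_0=0$, $L^2=E_0$ and $y(0)=-\sqrt{2E_0}$. Constants may now depend on the datum, and $o(1)$ refers to $\nu\to0$.

\medskip
\textbf{The rotational part is negligible.} We claim that, for every $T$,
\begin{equation}\label{small}
\sup_{t\geq0}K(t)\to0,\qquad \nu\int_0^T\|\omega\|^2\to0 .
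\end{equation}
Fix $\delta\in(0,E_0)$. Letting first $\nu$ and then $\eta$ tend to $0$ in \eqref{transfer}, we see that \eqref{small} holds with both time intervals replaced by $[0,t_\delta]$. In particular
\begin{equation}\label{Etdelta}
E(t_\delta)=\delta+o(1).
\end{equation}
After $t_\delta$ we have $K\leq\delta+o(1)$ and, by \eqref{enstrophy}, $\nu\int_{t_\delta}^T\|\omega\|^2\leq2\delta+o(1)$. Since $\delta$ is arbitrary, \eqref{small} follows.

\medskip
\textbf{A closed law for the body.} We claim that, for every $T$,
\begin{equation}\label{law}
\sup_{0\leq t\leq T}\Big|\,y(t)+\sqrt{2E_0}-\nu\Psi(h(t))\Big|\to0 .
\end{equation}
We have to show that the integral in \eqref{integrated} tends to $0$. By \eqref{cross} and \eqref{small}, its viscous part is at most $C\nu\int_0^T\|\omega\|=o(1)$. To treat $\cN$, take $\delta=E_0/4$ and assume, as we may, that $T>T_\delta$. By \eqref{descent} and \eqref{N2}, for every $\eta\in(0,h_0]$,
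\[
\int_0^{t_\delta}\frac{|\cN|}{\sqrt M}\leq C\int_0^{t_\delta}|\cN|\,|h'|\leq\frac C\eta\sup K+C\eta^{1/7}.
\]
So \eqref{law} holds on $[0,t_\delta]$. As $y(t_\delta)=-\frac12\sqrt{2E_0}$, we get $\nu\Psi(h(t_\delta))=\frac12\sqrt{2E_0}+o(1)$.

Let $[t_\delta,t']$ be the largest subinterval of $[t_\delta,T]$, starting at $t_\delta$, on which $\nu\Psi(h)\geq\frac14\sqrt{2E_0}$. On this interval $h\leq C\nu^4$ by \eqref{Psi}, hence $M^{-1/2}\leq C\nu$. By \eqref{N1} and \eqref{small},
\[
\int_{t_\delta}^{t'}\frac{|\cN|}{\sqrt M}\leq C\nu\int_0^T\|\omega\|^2=o(1).
\]
So \eqref{law} holds on $[0,t']$. By \eqref{Etdelta}, $|y(t')|\leq\frac12\sqrt{2E_0}+o(1)$, and therefore $\nu\Psi(h(t'))\geq\frac12\sqrt{2E_0}-o(1)$. For small $\nu$ this forces $t'=T$, and \eqref{law} is proved. We have also shown that $h\leq h_0$ on $[0,T]$ for small $\nu$.

\subsection{Proof of the first part}

As long as $h$ is bounded from below by a fixed positive number, $\nu\Psi(h)=o(1)$, and \eqref{law} reads
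\[
h'=-\sqrt{2E_0/M(h)}+o(1).
\]
By continuous dependence for this differential equation, $h\to h^E$ in $C^1([0,T])$ for every $T<T^*$. The field $V_h$, extended by $e_z$ in the body, depends continuously on $h\in I$ in $L^2(\Omega)$. So \eqref{split} and \eqref{small} give $u\to u^E$ in $L^\infty(0,T;L^2(\Omega))$, and $E(T)\to E_0$.

Let $\delta\in(0,E_0)$ and $T<T^*$. By \eqref{descent},
\[
t_\delta\leq T+\int_0^{h(T)}\sqrt{\frac{M}{2\delta}} .
\]
Letting $\nu\to0$ and then $T\to T^*$, we find $\limsup t_\delta\leq T^*$. By \eqref{Etdelta}, $\limsup E(t)\leq\delta$ for $t>T^*$. Since $\delta$ is arbitrary, $E(t)\to0$.

\subsection{Proof of the second part}

The assertion on the vorticity is contained in \eqref{small}. By \eqref{energy}, the sum of the two measures gives the mass $E(t_1)-E(t_2)$ to the time interval $[t_1,t_2]$. By the first part, its total mass tends to $E_0$ and it concentrates at $t=T^*$. So we may work on $[0,T]$, for some $T>T^*$.

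By \eqref{W1} and \eqref{small}, $\nu\int_0^T(\|\nabla w\|^2+\|w\|_\partial^2)\to0$. By the Cauchy-Schwarz inequality, replacing $u$ by $h'V$ changes the two measures by $o(1)$ in total variation. After this replacement their masses are
\[
\nu\int_0^TR_0(h)|h'|^2\qquad\text{and}\qquad\nu\int_0^T(R-R_0)(h)|h'|^2,
\]
and the sum of these tends to $E_0$. For fixed $\eta>0$, the times at which $h\geq\eta$ contribute $O(\nu)$. Moreover $R_0/R\to\kappa/(\kappa+2\alpha)$ as $h\to0$, by \eqref{asym}. This gives the limits of the two masses.

Outside any fixed neighborhood of $\cC$, the fields $V$ and $\nabla V$ are bounded by Lemma \ref{potential}, so the mass there is $O(\nu)$. Every limit measure is therefore carried by $\{T^*\}\times\cC$. Being symmetric, it is a multiple of $\delta_*$.

\subsection{Proof of the third part}

By \eqref{law} and \eqref{small}, $\nu\Psi(h)$ is bounded on $[0,T]$ and
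\[
E=\tfrac12y^2+o(1)=\tfrac12\big(\sqrt{2E_0}-\nu\Psi(h)\big)^2+o(1).
\]
With the definition of $h_\infty$, \eqref{Psi} reads $\Psi(h)\sim\sqrt{2E_0}\,(h_\infty/h)^{1/4}$ as $h\to0$. For $h\geq\eta$, both $\nu\Psi(h)$ and $\nu h^{-1/4}$ are $O(\nu)$. Hence, uniformly on $[0,T]$,
\[
\nu\Psi(h)=\sqrt{2E_0}\,\nu\,(h_\infty/h)^{1/4}+o(1),
\]
which gives the formula for $E$. For $t>T^*$ we know that $E(t)\to0$, so $h(t)/\nu^4\to h_\infty$. This ends the proof of Theorem \ref{main}.\qed

\end{document}
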